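\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\hr}{\mathfrak{h}^{\mathrm{reg}}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\dd}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\KZ}{KZ}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\add}{add}

\begin{document}
\title{Isomorphism and Morita Classification of Cherednik Algebras for All Parameters}
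\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every complex reflection group and all parameter values, we classify the rational Cherednik algebras up to isomorphism, Morita equivalence and derived equivalence, and their spherical subalgebras up to isomorphism and Morita equivalence.
\end{abstract}
\maketitle

\section{Introduction}

Berest, Etingof and Ginzburg \cite{BEG2} classified the rational Cherednik algebras of the symmetric group, and their spherical subalgebras, up to isomorphism and Morita equivalence when the parameter is transcendental. In this paper we remove the restrictions on both the group and the parameter. The answer is simplest in a slightly unusual parametrization, which we describe first.

Let $W\subset \mathrm{GL}(\h)$ be a finite complex reflection group with $\h^W=0$. Put $n=\dim\h$ and $V=\h\oplus\h^*$. For each reflecting hyperplane $\alpha$, choose an equation $x_\alpha\in\h^*$. The pointwise stabilizer $W_\alpha$ is cyclic of order $\ell_\alpha$, and it acts on $x_\alpha$ by the character $\xi=\det_{\h^*}$. Let $e_{\alpha,m}\in\C W_\alpha$ be the idempotent of $\xi^m$. For a $W$-module $\tau$, let $n_{\alpha,m}(\tau)$ be the rank of $e_{\alpha,m}$ on $\tau$. We often drop the index $\alpha$.

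A \emph{parameter} is a $W$-invariant family $a$ of functions $a_\alpha:\Z\to\C$ with $a_\alpha(m+\ell_\alpha)=a_\alpha(m)+\ell_\alpha$. The \emph{rational Cherednik algebra} $H_a$ is the subalgebra of $\dd:=\dd(\hr)\#W$ generated by $\C[\h]$, $W$ and the commuting Dunkl operators \cite{DO}
$$
T_v=\partial_v+\sum_\alpha\frac{x_\alpha(v)}{x_\alpha}\sum_{m\bmod \ell_\alpha}\bigl(a_\alpha(m)-m\bigr)\,e_{\alpha,m}\,,\qquad v\in\h .
$$
Its \emph{spherical subalgebra} is $B_a=\e H_a\e$, where $\e=|W|^{-1}\sum w$. We write $a\equiv a'$ if every $a_\alpha-a'_\alpha$ is constant. In that case the two algebras are conjugate by a product of complex powers of the $x_\alpha$. For a Coxeter group, the algebra $H_c$ of \cite{BEG2} corresponds to $a_\alpha(0)=0$, $a_\alpha(1)=1-2c_\alpha$.

Two groups act on the parameters. The first is the normalizer $\NN$ of $W$ in $\mathrm{Sp}(V)$. The presentation of $H_a$ as a symplectic reflection algebra \cite{EG} involves only the symplectic form and the elements $\sum_m(a_\alpha(m+1)-a_\alpha(m))e_{\alpha,m}\in\C W_\alpha$. Conjugating these elements by $g\in\NN$ defines a parameter $ga$, up to $\equiv$, and a filtered isomorphism $H_a\cong H_{ga}$ fixing $\e$. This action factors through the finite group $\mathrm{Aut}(W)$.

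The second is the group $\Sg$ of $W$-invariant families $\pi$ of bijections $\pi_\alpha:\Z\to\Z$ with $\pi_\alpha(m+\ell_\alpha)=\pi_\alpha(m)+\ell_\alpha$. It acts by $\pi a=a\circ\pi^{-1}$. We call $\pi$ a \emph{shift} if each $\pi_\alpha(m)-m$ is constant. We denote by $\Sg_0$ the finite subgroup preserving each set $\{1,\dots,\ell_\alpha\}$. All isomorphisms and equivalences below are $\C$-linear.

\begin{theorem}\label{T1}
Let $a,a'$ be arbitrary parameters.

$(a)$ $H_a\cong H_{a'}$ if and only if $ga'\equiv\pi a$ for some $g\in\NN$ and some shift $\pi$.

$(b)$ $B_a\cong B_{a'}$ if and only if $ga'\equiv\pi a$ for some $g\in\NN$ and $\pi\in\Sg_0$.
\end{theorem}

Let $\Delta(\tau)$ and $L(\tau)$ be the standard and simple modules in the category $\OO_a$ of \cite{GGOR}, and put
$$
h_{a,\pi}(\tau)=\frac1{\dim\tau}\sum_\alpha\sum_{m\bmod\ell_\alpha}\bigl(\pi_\alpha(m)-a_\alpha(m)\bigr)\,n_{\alpha,m}(\tau).
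$$
Thus $h_a:=h_{a,1}$ gives the lowest weight of the Euler field on $\Delta(\tau)$. We say that $\pi$ is \emph{admissible} for $a$ if each $\pi_\alpha$ is increasing on every level set of $a_\alpha$. We say that $\pi$ is \emph{monotone} for $a$ if, in addition,
$$
h_{a,\pi}(\tau)-h_{a,\pi}(\sigma)>0\quad\text{whenever }\tau\ne\sigma\text{ and }[\Delta(\sigma):L(\tau)]\neq0 .
$$
These differences are always rational. In Section 2 we attach to every $\pi$ an explicit $H_{\pi a}$-$H_a$-bimodule $Q_\pi\subset\dd$.

\begin{theorem}\label{T2}
Let $a,a'$ be arbitrary parameters.

$(a)$ $H_a$ and $H_{a'}$ are Morita equivalent if and only if $ga'\equiv\pi a$ for some $g\in\NN$ and some $\pi$ monotone for $a$.

$(b)$ $B_a$ and $B_{a'}$ are Morita equivalent if and only if $ga'\equiv\pi a$ for some $g\in\NN$ and some admissible $\pi$ such that $\e Q_\pi\e$ and $\e Q_{\pi^{-1}}\e$ are mutually inverse bimodules.
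\end{theorem}

\begin{theorem}\label{T3}
$H_a$ and $H_{a'}$ are derived equivalent if and only if $ga'\equiv\pi a$ for some $g\in\NN$ and $\pi\in\Sg$.
\end{theorem}

For Coxeter groups these statements take a familiar form. As in \cite{BEG2}, we call $c$ \emph{regular} if the Hecke algebra with parameter $e^{2\pi ic}$ is semisimple.

\begin{corollary}\label{C1}
Let $W$ be a finite Coxeter group. In each statement below, the condition is to hold for some automorphism $\theta$ of the Coxeter graph and all $\alpha$.

$(a)$ $H_c\cong H_{c'}$ if and only if $c'_{\theta\alpha}=\pm c_\alpha$.

$(b)$ $B_c\cong B_{c'}$ if and only if $c'_{\theta\alpha}\in\{c_\alpha,-1-c_\alpha\}$.

$(c)$ $H_c$ and $H_{c'}$ are derived equivalent if and only if $c'_{\theta\alpha}\in\pm c_\alpha+\Z$. For regular $c$, this condition is also necessary and sufficient for Morita equivalence of $H_c$ and $H_{c'}$, and of $B_c$ and $B_{c'}$.
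\end{corollary}

\begin{corollary}\label{C2}
Let $W$ be a Coxeter group with one class of reflections, and let $c$ be non-regular (hence rational).

$(a)$ $H_c$ and $H_{c'}$ are Morita equivalent if and only if $c'\in\Q$ and $|c|-|c'|\in\Z$.

$(b)$ Let $W$ be a symmetric group. If $-1<c<0$, then $B_c$ and $B_{c'}$ are Morita equivalent if and only if $c'\in\{c,-1-c\}$. Otherwise they are Morita equivalent if and only if $c'\in\Q\setminus(-1,0)$ and $|c|-|c'|\in\Z$.
\end{corollary}

Corollary~\ref{C1} solves, for all Coxeter groups, the classification problem of \cite[Conjecture 8.12]{BEG1}. In particular it gives the extension to all regular $c$ expected in \cite[\S6]{BEG2}. Corollary~\ref{C2} shows that the Morita classification of \cite{BEG2} does not extend to all $c$. For example, $H_{1/3}(S_3)$ and $H_{2/3}(S_3)$ are derived equivalent but not Morita equivalent.

We now comment on the proofs and on earlier work. The `if' parts of Theorem~\ref{T1} are known; see \cite{BC} for $(b)$. The `if' part of Theorem~\ref{T3} rests on a theorem of Losev \cite{L2}. Morita equivalences given by translations were known for regular parameters \cite{BEG1} and in type $A$ \cite{GS,BE}. Rouquier \cite{Ro} and Losev \cite{L1} proved equivalences of categories $\OO$ when the highest weight orders agree. We use Rouquier's description of Specht modules, and pass from category $\OO$ to the whole algebra by a splitting criterion of Horrocks type.

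The `only if' parts come from reduction modulo $p$. Here the closest work is that of Tikaradze \cite{T}. He solved the Morita problem for products of finite subgroups of $\mathrm{SL}_2$, and for $S_m$ at certain pairs of rational parameters with denominators prime to $m!$. From \cite{T} we take the specialization to $\F_p$, the use of a $K_0$-class independent of $p$, and the lifting of automorphisms of the center. His argument needs a Morita equivalence modulo $p$ with the Weyl algebra crossed with $W$, which is not available in general. We replace it by a bimodule that is invertible only in codimension one on $\h$, and read off the parameter along the codimension two strata of $V/W$.

Finally, for $W=\Z/2$ the classification of the algebras $B_c$ goes back to Dixmier, Stafford and Hodges (see the references in \cite{BEG2}). For cyclic $W$, Theorem~\ref{T1}$(b)$ is due to Bavula and Jordan \cite{BJ}.

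\section{Shift Bimodules}

In this section the ground ring $R$ is a normal Noetherian domain. It is an algebra over a fixed, sufficiently large, finitely generated subring of $\C$ that contains $1/|W|$ and over which all the data above are defined. Parameters take values in $R$, and differential operators have no divided powers. The PBW decomposition $H_a=R[\h]\otimes RW\otimes R[\h^*]$ holds in this generality. Over $R$, \emph{admissible} means that $a(m)-a(r)$ is a unit whenever $r<m$ and $\pi(r)>\pi(m)$.

We start in rank one, where our bimodules are a form of the reflection functors of \cite{CBH}. For $f\in R[z]$ and $m,m'\in\Z$, put
$$[m',f,m]=x^{m'-m}f(x\partial-m)\,e_m .$$
Then $[m'',g,m'][m',f,m]=[m'',gf,m]$, and
$$xe_m=[m+1,1,m],\qquad Te_m=[m-1,z+a(m),m].$$
Define
\begin{equation}\label{e1}
Q^1_\pi(a)=\bigoplus_{(m',m)\in\Z^2/\Z(\ell,\ell)}[m',R[z]f_{m',m},m],\qquad
f_{m',m}=\prod_{r\le m,\ \pi(r)>m'}(z+a(r)).
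\end{equation}
The elements $x^iT^je_m$ form a basis of $Q^1_1(a)$, so this is the rank one Cherednik algebra. If $r\le m$ and $\pi'\pi(r)>m''$, then either $\pi(r)>m'$ or $\pi(r)\le m'$. Considering these two cases shows that $Q^1_{\pi'}(\pi a)\,Q^1_\pi(a)\subset Q^1_{\pi'\pi}(a)$.

In general, let $\delta=\prod x_\alpha$, $\delta_\alpha=\delta/x_\alpha$, $U_\alpha=\{\delta_\alpha\ne0\}\subset\h$ and $U=\bigcup U_\alpha$. The complement of $U$ has codimension at least $2$. Split $\h$ into $\alpha$ and a $W_\alpha$-stable line, and set
$$
Q^\alpha_\pi=\bigl(Q^1_{\pi_\alpha}(a_\alpha)\otimes\dd(\alpha)\bigr)[\delta_\alpha^{-1}],\qquad
Q_\pi=Q_\pi(a)=\bigcap_\alpha Q_\pi^\alpha W=\bigcap_\alpha WQ^\alpha_\pi\ \subset\ \dd .
$$
The two intersections agree because $Q^\alpha_\pi w=wQ_\pi^{w^{-1}\alpha}$. Clearly $Q_\pi$ is graded and $WQ_\pi W=Q_\pi$. Multiplying by high powers of $\delta_\alpha$, we find
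\begin{equation}\label{e2}
R[U_\alpha]\,Q_\pi=Q^\alpha_\pi W,\qquad Q_\pi\,R[U_\alpha]=WQ^\alpha_\pi .
\end{equation}
If $s$ is the shift by $(t_\alpha)$ and $\delta^t=\prod x_\alpha^{t_\alpha}$, then \eqref{e1} gives
\begin{equation}\label{e3}
Q_{s\pi}(a)=\delta^t\,Q_\pi(a),\qquad Q_{\pi s}(a)=Q_\pi(sa)\,\delta^t .
\end{equation}

Put $P=R[\h]\otimes R[\h^*]$. We let $R[\h]$ act on $Q_\pi$ on the left, and $R[\h^*]$ on the right through the Dunkl operators of $H_a$. The next lemma shows that this makes $Q_\pi$ a module over the \emph{commutative} ring $P$.

\begin{lemma}\label{L1}
We have $Q_1(a)=H_a$ and $Q_{\pi'}(\pi a)Q_\pi(a)\subset Q_{\pi'\pi}(a)$. The bimodule $Q_\pi$ is finitely generated over $P$, over $H_a$ and over $H_{\pi a}$.
\end{lemma}

\begin{proof}
Each $T_v$ is the sum of an element of $Q^\alpha_1$ and an element of $R[U_\alpha]\#W$. By induction on the length of a monomial in the $T_v$, we get $R[U_\alpha]H_a\subset Q_1^\alpha W$. Both sides have the same associated graded for the order filtration, so they are equal. Since $H_a$ is free over $R[\h]$, it follows that $H_a=Q_1$. Next,
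$$Q_{\pi'}Q_\pi\subset Q^\alpha_{\pi'}WQ_\pi=Q^\alpha_{\pi'}Q_\pi\subset Q^\alpha_{\pi'\pi}W\quad\text{for all }\alpha .$$
Finally, if $|\pi(m)-m|\le N$ for all $m$, then $\deg f_{m',m}\ge m-m'-N$. Hence $\gr Q_\pi\subset\delta^{-N}R[V]\#W$ is a finite $R[V]$-module.
\end{proof}

\begin{lemma}\label{L2}
Let $\pi$ be admissible.

$(a)$ $Q^1_\pi$ and $Q^1_{\pi^{-1}}$ are mutually inverse. The ideals $Q_{\pi^{-1}}Q_\pi$ and $Q_\pi Q_{\pi^{-1}}$ contain a power of each $\delta_\alpha$. For any $\pi'$, we have $Q_{\pi'}(\pi a)=\{D\in\dd: DQ_\pi\subset Q_{\pi'\pi}\}$.

$(b)$ $Q_\pi$ is a reflexive $P$-module, locally free of rank $|W|$ over $U\times\h^*$. Over $U_\alpha$ there is an isomorphism of right $H_a$-modules $H_a/x_\alpha H_a\to Q_\pi/x_\alpha Q_\pi$. It is linear over the functions on $\alpha$, and it intertwines left multiplication by $e_{\alpha,m}$ with left multiplication by $e_{\alpha,\pi(m)}$.
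\end{lemma}

\begin{proof}
$(a)$ The $(m,m)$-component of $Q^1_{\pi^{-1}}Q^1_\pi$ is the ideal of $R[z]$ generated by the polynomials
$$\prod_{r>m,\ \pi(r)\le m'}(z+a(r))\prod_{r\le m,\ \pi(r)>m'}(z+a(r)),\qquad m'\in\Z .$$
Given a maximal ideal of $R[z]$, let $J$ be the set of $r$ such that $z+a(r)$ lies in it. Then $\pi$ is increasing on $J$. So we can choose $m'$ such that, for $r\in J$, the conditions $r\le m$ and $\pi(r)\le m'$ are equivalent. The corresponding polynomial is not in the maximal ideal. As $\pi^{-1}$ is admissible for $\pi a$, this proves the first claim, and \eqref{e2} gives the second. If $DQ_\pi\subset Q_{\pi'\pi}$, then $DQ_\pi Q_{\pi^{-1}}\subset Q_{\pi'}$. Hence $D\in WQ^\alpha_{\pi'}$ for all $\alpha$.

$(b)$ The $(\pi(r),m)$-component of $Q^1_\pi/xQ^1_\pi$ is zero for $m<r$. For $m\ge r$ it is $R[z]/(z+a(r))$, generated by $f_{\pi(r),m}$. For $m>r$, right multiplication by $T$ takes the generator of the $(\pi(r),m-1)$-component to the generator of the $(\pi(r),m)$-component, up to a factor. The factor is $1$ if $\pi(m)>\pi(r)$, and is the unit $a(m)-a(r)$ otherwise. So the element $u=\sum_{r\bmod\ell}[\pi(r),f_{\pi(r),r},r]$ satisfies
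$$ux\in xQ^1_\pi,\qquad uQ^1_1+xQ^1_\pi=Q^1_\pi,\qquad ue_m=e_{\pi(m)}u .$$
By \eqref{e2}, left multiplication by $u$ gives a surjection $H_a/x_\alpha H_a\to Q_\pi/x_\alpha Q_\pi$ over $U_\alpha$. Over $\hr$ the module $Q_\pi$ becomes $\dd$, which is free of rank $|W|$. Thus all fibers of $Q_\pi$ over $U\times\h^*$ have dimension at most the generic rank. It follows that $Q_\pi$ is locally free there and that the surjection is bijective. Finally, $Q_\pi$ is the module of sections of this vector bundle, by its definition and \eqref{e2}. Hence it is reflexive.
\end{proof}

\section{Reduction Modulo $p$}

In this section $R=k=\overline{\F}_p$ with $p\equiv1\bmod|W|$. All data, \emph{including the parameters}, are defined over $\F_p$. The Weyl algebra $\dd(\h)$ is Azumaya over its center $S=k[x_i^p,\partial_i^p]$, and we identify $\Spec S$ with $V$. Put $Z=S^W$. A hat denotes completion at the origin, and $\Lambda=\hat S\#W$. By a reflexive $\Lambda$-module we mean a finite one that is reflexive over $\hat S$.

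The function $a_\alpha$ has exactly one zero modulo $p\ell$ in each residue class modulo $\ell$. Enumerate its zeros, $W$-invariantly, as an increasing sequence $(m_i)_{i\in\Z}$. Then $m_{i+\ell}=m_i+p\ell$. The parameter $a^0(m)=m$ gives $H_{a^0}=\dd(\h)\#W$ and has zeros $pi$. There is a unique $\pi_a\in\Sg$ with $\pi_a(pi)=m_i$. It is admissible for $a^0$, and $\pi_aa^0=a$. Put $F_a=Q_{\pi_a}(a^0)$. By Lemma~\ref{L2}$(a)$,
\begin{equation}\label{e4}
\End_{H_{a^0}}(F_a)=H_a,\qquad \Hom_{H_{a^0}}(F_a,F_{a'})=Q_{\pi_{a'}\pi_a^{-1}}(a).
\end{equation}
The algebra $H_{a^0}$ is prime and finite over its normal center $Z$. Hence \eqref{e4} shows that \emph{$Z$ is the center of both $H_a$ and $B_a$}. (For type $A$, compare \cite{BFG}.)

Let $C\subset P$ be the polynomial subalgebra generated by the $p$-th powers of the basic invariants in $k[\h]$ and in $k[\h^*]$. It is central in $H_a$: for an invariant $f$ in either algebra, $(\mathrm{ad}\,f)^2$ kills the generators of $H_a$. By PBW, $H_a$ is a free $C$-module of finite rank, so it is Cohen--Macaulay. The fiber of $\Spec Z\to\Spec C$ over the origin is finite and stable under the torus defined by the Euler grading. So it consists of the origin alone. Hence completion at the origin means the same thing over $C$, $P$ and $Z$. The same is true of reflexivity, which can be tested over $C$.

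As in \cite{BK}, the projective cover $\Sigma$ of $k[\h]/(x_i^p)$ over $\hat H_{a^0}$ gives a $W$-equivariant splitting $\widehat{\dd(\h)}=\End_{\hat S}(\Sigma)$. Define
$$E_a=F_a\otimes_{\dd(\h)}\Sigma .$$
This is a reflexive $\Lambda$-module, and \eqref{e4} becomes
\begin{equation}\label{e5}
\End_\Lambda(E_a)=\hat H_a,\qquad\Hom_\Lambda(E_a,E_{a'})=\hat Q_{\pi_{a'}\pi_a^{-1}} .
\end{equation}
Suppose we move the enumeration of zeros by one step on an orbit of hyperplanes. By \eqref{e3}, this twists $E_a$ by the character of $\prod x_\alpha$, taken over that orbit, or by its inverse. These characters generate the character group of $W$. So \emph{every twist of $E_a$ by a character can be obtained by changing the enumeration}.

Fix $\alpha$. For a reflexive $\Lambda$-module $E$, let $d_i(E)$ be the multiplicity of $\xi^{-i}|_{W_\alpha}$ in the fiber of $E$ at the generic point of $V^{W_\alpha}$. Define $f_E:\Z\to\Z$, up to a constant, by $f_E(i+1)-f_E(i)=d_i(E)$. Similarly, for a virtual right $W$-module $\kappa$, define $G_\kappa$ by
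$$G_\kappa(0)=0,\qquad G_\kappa(m+1)-G_\kappa(m)=n_{\alpha,m}(\kappa).$$
For $\kappa=\ep\,\C W$ we write $G_\ep$. Thus
\begin{equation}\label{e6}
G_1(m)=|W|\,m/\ell,\qquad G_\e(m)=\lceil m/\ell\rceil .
\end{equation}

\begin{lemma}\label{L3}
For $E=\kappa\otimes_{kW}E_a$ we have $f_E(i)=p^{n-1}G_\kappa(m_i)+\mathrm{const}$.
\end{lemma}

\begin{proof}
The fiber of $\Sigma$ at the generic point of $V^{W_\alpha}$ is $k[x]/(x^p)\otimes\Sigma'$, where $x=x_\alpha$. Here $\Sigma'$ is a $\dd(\alpha)$-module of dimension $p^{n-1}$ with trivial $W_\alpha$-action. Note that $\xi^i\otimes k[x]/(x^p)\cong x^{pi}k[x]/x^{p(i+1)}k[x]$. By \eqref{e2}, the $\xi^{-i}$-isotypic part of the fiber of $E_a$ is therefore
$$\mathrm{Ind}_{W_\alpha}^W\Bigl(Q^1_{\pi_a}\otimes_{Q^1_1(a^0)}x^{pi}k[x]/x^{p(i+1)}k[x]\Bigr)\otimes\Sigma' .$$
We have $[m',f,m]\,x^m=f(0)x^{m'}$. If $m\ge pi$ and $m'<m_i$, then $f_{m',m}$ has the factor $z+a^0(pi)=z$. So $Q^1_{\pi_a}$ maps $x^{pi}k[x]$ into $x^{m_i}k[x]$. In the same way, its inverse maps $x^{m_i}k[x]$ into $x^{pi}k[x]$. Hence the module in brackets is $x^{m_i}k[x]/x^{m_{i+1}}k[x]$, and
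$$d_i(E)=p^{n-1}\sum_{m_i\le m<m_{i+1}}n_{\alpha,m}(\kappa).\qedhere$$
\end{proof}

The next lemma is standard; compare \cite[\S3]{T}.

\begin{lemma}\label{L4}
$(a)$ Every automorphism $\phi$ of $Z$ lifts to an automorphism of $S$ that fixes the origin and normalizes $W$. The resulting automorphism of $W$ is induced by an element of $\NN$.

$(b)$ Let $E,E'$ be nonzero reflexive $\Lambda$-modules whose endomorphism rings are isomorphic as $\hat Z$-algebras. Then $E'\cong\chi\otimes E$ for a character $\chi$ of $W$.
\end{lemma}

\begin{proof}
$(a)$ Let $V^\circ\subset V$ be the locus where $W$ acts freely. Its complement has codimension at least $2$, and $V^\circ/W$ is the smooth locus of $\Spec Z$. By purity, $V^\circ$ has no nontrivial connected \'etale Galois covers of order prime to $p$. So $\phi$ lifts to $V^\circ$, and hence to $V$. The lift normalizes $W$, and therefore fixes the origin.

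The differential at the origin shows that the resulting automorphism of $W$ preserves the character of $V$. It is thus induced by an element of $\mathrm{GL}(V)$ over $\C$. Any two $W$-invariant symplectic forms on $V$ are conjugate under the centralizer of $W$, so this element can be taken in $\NN$.

$(b)$ Outside codimension $2$, the two modules descend to vector bundles on $\Spec\hat Z$ with isomorphic endomorphism algebras. These bundles differ by a line bundle. Since $\hat S$ is local and factorial, that line bundle comes from a character. The isomorphism extends by reflexivity.
\end{proof}

\section{Proof of Theorem~\ref{T1}}

If $s$ is a shift, then $H_{sa}=\delta^tH_a\delta^{-t}$ by \eqref{e3}. If $\pi\in\Sg_0$, the polynomials $\prod_{m'<r\le m}(z+a(r))$ with $m,m'\in\ell\Z$ are the same for $a$ and $\pi a$. An invariant operator $D$ satisfies $D\e\in H_a$ if and only if $De_{\alpha,0}\in Q^\alpha_1$ for all $\alpha$. Hence $B_{\pi a}=B_a$. This proves the `if' parts.

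For the converse we prove a statement that will also be used for Theorems~\ref{T2} and~\ref{T3}.

\begin{proposition}\label{P1}
Let $\ep\in\{1,\e\}$, $A=\ep H_a\ep$ and $A'=\ep H_{a'}\ep$. Suppose that $A$ and $A'$ are Morita equivalent, or that $\ep=1$ and they are derived equivalent. Then $ga'\equiv\pi a$ for some $g\in\NN$ and $\pi\in\Sg$. If $A\cong A'$, then $\pi$ can be taken to be a shift when $\ep=1$, and in $\Sg_0$ when $\ep=\e$.
\end{proposition}

\begin{proof}
\emph{Step 1: specialization.} The equivalence is given by an invertible $A$-$A'$-bimodule or by a two-sided tilting complex \cite{Ri}. Call it $X$. By Quillen's theorem, $K_0(H_{a'})=K_0(\C W)$. Let $\kappa$ be the class of $X\otimes_{A'}\ep H_{a'}$ in this group. If $X$ comes from an isomorphism, then $\kappa=\ep\,\C W$. In the derived case we shift $X$ so that $\dim\kappa\ge0$.

Choose a regular finitely generated subring $R_0\subset\C$ over which everything is defined. This includes $X$, the equality defining $\kappa$, the $|W|$-th roots of unity, and representatives for the image of $\NN$ in $\mathrm{Aut}(W)$. After localizing $R_0$, the model of $X$ is perfect on each side, and the maps from $A$ and $A'$ to its derived endomorphism rings are isomorphisms. Indeed, these conditions involve only finitely many generators and relations. They are preserved by base change. So $X$ gives an equivalence, with the same $\kappa$, over every residue field of $R_0$.

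The homomorphisms $R_0\to\F_p$, for varying $p$, form a Zariski dense subset $\mathcal X\subset\Spec R_0$; see \cite[\S4]{T}. Section 3 applies at each of them. We shall repeatedly replace $\mathcal X$ by a dense subset. This is possible whenever $\mathcal X$ is divided into finitely many parts.

\emph{Step 2: the center.} At each point of $\mathcal X$, the equivalence induces an automorphism $\phi$ of $Z$. By Lemma~\ref{L4}$(a)$, this gives an outer automorphism of $W$, which we may assume to be constant on $\mathcal X$.

The isomorphism $H_{a'}\cong H_{ga'}$ induces a filtered automorphism of $Z$ with associated graded $g$. Taking norms shows that its lift to $S$ preserves degrees. So the lift is linear and equals $g$ modulo $W$. Replacing $a'$ by a suitable $ga'$, and changing $X$ and $\kappa$ accordingly, we may assume that \emph{$\phi$ has a lift commuting with $W$}. We denote this lift again by $\phi$. It preserves each $V^{W_\alpha}$, so pulling back by $\phi$ does not change the numbers $d_i$.

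Let $(m_i)$ and $(m'_i)$ be the zeros of $a$ and $a'$. We claim that there is $\sigma\in\Sg$, depending on the point of $\mathcal X$, such that for every $\alpha$
\begin{equation}\label{e7}
G_\ep(m_{\sigma(i)})-G_\kappa(m'_i)\quad\text{is independent of }i .
\end{equation}

\emph{Step 3: Morita equivalences.} The reflexive module $E=X\otimes_{A'}\ep E_{a'}$ has endomorphism ring $\hat A$, on which the center acts through $\phi$. By Lemma~\ref{L4}$(b)$ it is a character twist of $\phi^*(\ep E_a)$. We choose the enumeration $(m'_i)$ so that the character is trivial:
\begin{equation}\label{e8}
X\otimes_{A'}\ep E_{a'}\cong\phi^*(\ep E_a).
\end{equation}
Lemma~\ref{L3} now gives \eqref{e7} with $\sigma=1$.

\emph{Step 4: derived equivalences.} Fix $\alpha$, and let $\q\subset\hat Z$ be the prime ideal of $V^{W_\alpha}$. The ring $\hat S_\q$ is regular of dimension $2$, so reflexive $\Lambda_\q$-modules are projective. Every character of $W_\alpha$ extends to $W$. Galois descent therefore shows that the indecomposable projectives are the modules $\xi^{-i}\otimes\hat S_\q$, $i\in\Z/\ell$. Let $\beta_i$ be the classes of their simple tops. The Euler pairing of $y\in K_0(\Lambda_\q)$ with $\beta_i$ is $d_i(y)$. By the Koszul resolution, the Euler form on the $\beta_i$ is the Cartan matrix of affine type $A_{\ell-1}$.

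By Lemma~\ref{L3}, $(E_a)_\q$ and $(E_{a'})_\q$ are projective generators. Hence $X$ gives a $\hat Z_\q$-linear autoequivalence of $D^b(\Lambda_\q)$ taking $(\phi^*E_a)_\q$ to $(X\otimes^L E_{a'})_\q$. Let $\Psi$ be its action on Grothendieck groups. Over the punctured spectrum, $\Lambda_\q$ is Morita equivalent to its center. There the autoequivalence is a tensor product with a shifted line bundle. Since $\dim\kappa\ge0$, the shift is even. So $\Psi$ preserves the rank, and it preserves the determinant of every class of rank zero.

Write formally $\beta_i=\eta_{i+1}-\eta_i$ with $\eta_{i+\ell}=\eta_i+\beta$, where $\beta=\sum_{i\bmod\ell}\beta_i$. Then $\Psi$ is an isometry of the affine root lattice, and it fixes $\beta$ because it preserves the rank. Such isometries are generated by $\mathrm{Aut}(A_{\ell-1})=\pm S_\ell$ and the transvections along $\beta$. So they have the form $\eta_i\mapsto\eta_{\sigma(i)}$ or $\eta_i\mapsto-\eta_{-\sigma(i)}$, with $\sigma(i+\ell)=\sigma(i)+\ell$. Accordingly, up to a constant,
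$$f_{\Psi y}(i)=f_y(\sigma(i))\quad\text{for all }y,\qquad\text{or}\qquad f_{\Psi y}(i)=-f_y(-\sigma(i))\quad\text{for all }y .$$
If $y$ has rank zero, its determinant is $\xi^{\,j}|_{W_\alpha}$ with $j=\sum_{i\bmod\ell}f_y(i)$. The second form inverts this determinant, so it is impossible for $\ell>2$. For $\ell=2$ the two forms describe the same isometries. Hence the first form holds, and Lemma~\ref{L3} gives \eqref{e7}.

\emph{Step 5: conclusion.} Define $\tilde\pi\in\Sg$ by $\tilde\pi(m_{\sigma(i)})=m'_i$. Then $\tilde\pi a=a'$ in $\F_p$, and by \eqref{e7}
\begin{equation}\label{e9}
G_\ep\circ\tilde\pi^{-1}-G_\kappa\quad\text{is constant for every }\alpha .
\end{equation}
This condition does not involve $p$. By \eqref{e6}, it has only finitely many solutions modulo shifts by multiples of $\ell$. So we may assume that, throughout $\mathcal X$, we have $\tilde\pi=s\pi$ with $\pi$ fixed and $s$ such a shift. These shifts change a parameter only by constants. Hence $\pi a\equiv a'$ at every point of $\mathcal X$, and therefore in $R_0$.

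If $X$ comes from an isomorphism, then $G_\kappa=G_\ep$. For $\ep=1$, condition \eqref{e9} says that $\pi$ is a shift. For $\ep=\e$, it says that $\pi\in\Sg_0$ up to a shift by multiples of $\ell$.
\end{proof}

Theorem~\ref{T1} and the `only if' part of Theorem~\ref{T3} follow.

\section{Proof of Theorem~\ref{T2}}

We use the following known facts about category $\OO$.

\smallskip
(O1) \cite[\S\S2--3]{GGOR} The category $\OO_a$ is highest weight. If $\tau\ne\sigma$ and $[\Delta(\sigma):L(\tau)]\ne0$, then $h_a(\tau)-h_a(\sigma)\in\Z_{>0}$. The multiplicity of $\Delta(\sigma)$ in the projective cover of $L(\tau)$ is $[\Delta(\sigma):L(\tau)]$.

(O2) \cite{Gi} Every primitive ideal of $H_a$ is the annihilator of some $L(\tau)$.

\smallskip
From now on $R=\C[[\hbar]]$ and $K=\C((\hbar))$. Put $\ba=a+\hbar\nu$, where $\nu=(\nu_\alpha)$ is a $W$-invariant family of $\ell_\alpha$-periodic functions. We take the values of $\nu$, one for each orbit and residue, linearly independent over $\Q$. Each difference $h_\ba(\tau)-h_\ba(\sigma)$ is zero or non-constant in $\hbar$. So category $\OO$ over $K$ is semisimple.

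\smallskip
(O3) (\cite[\S5]{GGOR}, \cite[\S5]{Ro}, \cite[\S2.4]{L1}) Category $\OO$ over $R$ is highest weight. Restricting to $\hr$ and taking monodromy gives an exact functor $\KZ$ to modules over the Hecke algebra $\mathcal H_R$. This algebra is a quotient of the group algebra of the braid group. It is free of rank $|W|$ over $R$ and depends only on the multisets $\{\exp(2\pi i\,\ba_\alpha(m)/\ell_\alpha)\}_{m\bmod \ell_\alpha}$. The modules $\KZ(\Delta_R(\tau))$ are lattices in the distinct simple modules of the split semisimple algebra $\mathcal H_K$. There is a projective object $P_{\KZ}$ with $\KZ(P_{\KZ})\cong\mathcal H_R$.

\smallskip
Fix $\pi$ admissible for $a$, and write $\mathbf Q=Q_\pi(\ba)$ and $\mathbf Q^-=Q_{\pi^{-1}}(\pi\ba)$. Primes will mark objects attached to $\pi a$ or $\pi\ba$. The Hecke algebras of $\ba$ and $\pi\ba$ coincide. Put $M_\tau=\mathbf Q\otimes_{H_\ba}\Delta_R(\tau)$. This is a graded module, finite over $R[\h]$, which agrees with $\Delta_R(\tau)$ over $\hr$. The modules $M_\tau$ are the direct summands of $\mathbf Q/\mathbf Q\h$, with multiplicities $\dim\tau$.

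The ideals $\mathbf Q^-\mathbf Q$ and $\mathbf Q\mathbf Q^-$ contain a power of $\delta$, so they kill no standard module. By (O2), applied over $\overline K\cong\C$, the bimodule $\mathbf Q\otimes K$ is invertible. Hence $M_\tau\otimes K\cong\Delta'_K(\tau')$ for a permutation $\tau\mapsto\tau'$. For translations this is Opdam's KZ twist; see \cite{BC}. By Lemma~\ref{L2}$(b)$, $n_{\alpha,\pi(m)}(\tau')=n_{\alpha,m}(\tau)$, so that
\begin{equation}\label{e10}
h_{\pi a}(\tau')=h_{a,\pi}(\tau).
\end{equation}

\begin{proposition}\label{P2}
For admissible $\pi$, the following are equivalent:

$(i)$ $\pi$ is monotone for $a$;

$(ii)$ $\KZ(\Delta_R(\tau))\cong\KZ(\Delta'_R(\tau'))$ for all $\tau$;

$(iii)$ the $P$-module $\mathbf Q$ is free at the point $(0,0)\in\h\times\h^*$, $\hbar=0$.

\noindent When they hold, $H_a$ and $H_{\pi a}$ are Morita equivalent.
\end{proposition}

\begin{proof}
$(i)\Rightarrow(ii)$. We follow Rouquier \cite[\S4.2]{Ro}. Suppose $\Ext^1(\Delta(\sigma),\Delta(\tau))\ne0$. Then $\Ext^1(\Delta(\sigma),L(\mu))\neq0$ for a composition factor $L(\mu)$ of $\Delta(\tau)$. By (O1), $\mu\ne\sigma$ and $[\Delta(\mu):L(\sigma)]\ne0$. So $(i)$ gives $h_{a,\pi}(\sigma)-h_{a,\pi}(\tau)>0$. By (O1) and \eqref{e10}, the same inequality holds if $\Ext^1(\Delta'(\sigma'),\Delta'(\tau'))\ne0$. By Nakayama's lemma, both statements remain true over $R$.

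Choose a total order on the $\tau$'s along which $\mathrm{Re}\,h_{a,\pi}$ is non-decreasing. Then the standard filtrations of both $P_{\KZ}$ and $P'_{\KZ}$ can be arranged in this order. Applying $\KZ$, we get two filtrations of $\mathcal H_R$ by saturated submodules. Their quotients are $\KZ(\Delta_R(\tau))^{\dim\tau}$ and $\KZ(\Delta'_R(\tau'))^{\dim\tau}$. Over $K$, both are the filtration by partial sums of isotypic components, taken in the same order. So the two filtrations coincide, and $(ii)$ follows from the Krull--Schmidt theorem.

$(ii)\Rightarrow(iii)$. Scale the isomorphism $\gamma:M_\tau\otimes K\to\Delta'_K(\tau')$ so that its restriction to $\hr$ is defined over $R$ and nonzero modulo $\hbar$. Then $\KZ(\gamma)$ is a map between isomorphic lattices in an absolutely simple module, and it is nonzero modulo $\hbar$. So it is bijective. Therefore $\gamma$ is an isomorphism over $\hr\times\Spec R$, as well as over $\h\times\Spec K$.

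Consider the open subset $Y^\circ=(U\times\Spec R)\cup(\h\times\Spec K)$ of $Y=\h\times\{0\}\times\Spec R$. Its complement has codimension at least $3$. The module $\mathbf Q$ is locally free at the points of $Y^\circ$. Over $U$ this is Lemma~\ref{L2}$(b)$. Over $K$ it holds because $\mathbf Q/\mathbf Q\h$ becomes free of rank $|W|$ over $K[\h]$. Thus $\gamma$ is an isomorphism between vector bundles on $Y^\circ$, defined outside codimension $2$. It extends to all of $Y^\circ$. Hence $\mathbf Q|_{Y^\circ}$ is trivial, and Lemma~\ref{A1} in the Appendix gives $(iii)$.

$(iii)\Rightarrow(i)$. The graded $R[\h]$-module $M_\tau$ is free at the origin, hence free. Since $M_\tau\otimes K\cong\Delta'_K(\tau')$, its generators lie in a single degree and transform by $\tau'$. So $M_\tau\cong\Delta'_R(\tau')$. This gives $(ii)$, which is symmetric in $\ba$ and $\pi\ba$. Hence $(iii)$ also holds for $\mathbf Q^-$, and $\mathbf Q^-\otimes M_\tau\cong\Delta_R(\tau)$.

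The multiplication map $\mathbf Q^-\otimes M_\tau\to\Delta_R(\tau)$ is thus an endomorphism of $\Delta_R(\tau)$, that is, a scalar. It is bijective over $\hr$, so the scalar is a unit. Therefore the image of $\mathbf Q^-\mathbf Q$ in $H_a$ kills no $L(\tau)$. By (O2), this image is all of $H_a$. The same holds in the other order. So $\mathbf Q/\hbar\mathbf Q$ is an invertible bimodule, and it takes $\Delta(\tau)$ to $\Delta'(\tau')$. It therefore preserves decomposition numbers, and $(i)$ follows from (O1) and \eqref{e10}.
\end{proof}

This proves the `if' part of Theorem~\ref{T2}$(a)$. That of $(b)$ is obvious. For the converse we need one more lemma.

\begin{lemma}\label{L5}
Let $\pi$ be admissible. If $Q_\pi(a)$ is free over $\C[\h\times\h^*]$ at the origin, then $\pi$ is monotone for $a$.
\end{lemma}

\begin{proof}
The map $\mathbf Q/\hbar\mathbf Q\to Q_\pi(a)$ is bijective over $U$, by \eqref{e2}. It is injective because $\mathbf Q$ is reflexive. Its cokernel $N$ is a bimodule whose left annihilator $J$ contains a power of each $\delta_\alpha$.

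The associated variety of $J$ is a Poisson subvariety of $V/W$. So it is a union of images of subspaces $\h^{W'}\times(\h^*)^{W'}$, for parabolic subgroups $W'$ \cite{BG}. Here $\h^{W'}$ does not meet $U$, so this variety has codimension at least $4$. The filtration of $\dd$ with $\deg x=\deg\partial=1$ induces a filtration on $N$ which is good both over $H_{\pi a}$ and over $\C[\h\times\h^*]$. Hence the support of $N$ in $\h\times\h^*$ also has codimension at least $4$.

Near the origin and off this support, $\mathbf Q/\hbar\mathbf Q$ is a trivial bundle, and so $\mathbf Q$ is locally free at these points. Lemma~\ref{A1}, with $Y=\{\hbar=0\}$, gives condition $(iii)$ of Proposition~\ref{P2}.
\end{proof}

Now suppose that $A=\ep H_a\ep$ and $A'=\ep H_{a'}\ep$ are Morita equivalent. We keep the notation of the proof of Proposition~\ref{P1}. By Step 3 we have $\sigma=1$, so $\tilde\pi=s\pi=\pi_{a'}\pi_a^{-1}$. This element is admissible modulo $p$. Hence $\pi$ is admissible over $\C$, and also over $R_0$ after a localization.

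The formation of $Q_{\pi}$ and $Q_{\pi^{-1}}$ commutes with the flat base change $R_0\to\C$. It also commutes with $R_0\to k$ on a dense open subset of $\Spec R_0$. Indeed, it does so over $U$ by \eqref{e2}. Moreover, a reflexive module is the kernel of a map of finite free modules, so by generic flatness its general fiber is reflexive.

The algebra $\End_\Lambda(\ep E_a)=\ep\hat H_a\ep$ is Cohen--Macaulay. By Lemma~\ref{A2} in the Appendix, $\phi^*(\ep E_a)\cong\ep E_a$. Since $X$ is a projective generator, \eqref{e8} now gives
\begin{equation}\label{e11}
\add(\ep E_{a'})=\add(\ep E_a),
\end{equation}
where $\add E$ is the class of summands of finite direct sums of copies of $E$. By \eqref{e3}, $Q_{\tilde\pi}$ differs from $Q_\pi$ only by an invariant monomial factor. So we may use $\pi$ in place of $\tilde\pi$ in \eqref{e5}.

Let $\ep=1$. By \eqref{e5} and \eqref{e11}, $\hat Q_\pi$ is a projective $\hat H_a$-module, and so it is free over $\hat C$. It is therefore maximal Cohen--Macaulay, hence free, over $\hat P$. Thus the fiber of $Q_\pi$ at the origin has dimension $|W|$ over $k$. By semicontinuity the same is true over $\C$. Lemma~\ref{L5} shows that $\pi$ is monotone, which proves $(a)$.

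Let $\ep=\e$, and consider the ideal $I=\e Q_{\pi^{-1}}\e Q_\pi\e$ of $B_a$. By \eqref{e5} and \eqref{e11}, its analogue $I_k$ over $k$ becomes the unit ideal after completion at the origin. Suppose that $I\ne B_a$ over $\C$. A simple $B_a/I$-module has the form $\e M$ for a simple $H_a$-module $M$. So (O2) gives a simple module $L\in\OO_a$ with $IL=0$ and $\e L\ne0$.

Let $L_0\subset L$ be generated, over the $R_0$-form of $H_a$, by a nonzero homogeneous vector of $\e L$. Its graded components are finite torsion-free $R_0$-modules. So $\e(L_0\otimes k)$ is nonzero. It is graded, bounded below and finite over $C$, so its support contains the origin. But it is killed by $I_k$, a contradiction. The same argument applies to $\e Q_\pi\e Q_{\pi^{-1}}\e$. This proves $(b)$. \qed

\section{Proof of Theorem~\ref{T3} and of the Corollaries}

It remains to prove the `if' part of Theorem~\ref{T3}. Call $\rho\in\Sg$ a \emph{translation} if $\rho_\alpha(m)\equiv m\bmod\ell_\alpha$ for all $\alpha$ and $m$. Translations form a normal subgroup, isomorphic to a lattice. Losev's theorem \cite[Theorem 1.2]{L2} says that Cherednik algebras whose parameters have integral difference are derived equivalent. In our notation, $H_a$ and $H_{\rho a}$ are derived equivalent for every translation $\rho$.

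Given $\pi$, consider the following finitely many affine functions of $\rho$:
\begin{itemize}
\item $(\rho a)(m)-(\rho a)(r)$, for $r<m$ with $\pi(r)>\pi(m)$;
\item $h_{\rho a}(\tau)-h_{\rho a}(\sigma)$, for all $\tau,\sigma$.
\end{itemize}
Those of the first kind are non-constant. Those of the second kind are non-constant or identically zero. Choose $\rho$ so that all the non-constant ones are large in absolute value. Since $h_{\rho a,\pi}-h_{\rho a}$ does not depend on $\rho$, (O1) shows that $\pi$ is monotone for $\rho a$. By Theorem~\ref{T2}$(a)$, $H_{\rho a}$ and $H_{\pi\rho a}$ are Morita equivalent. As $\pi\rho\pi^{-1}$ is a translation, $H_a$ and $H_{\pi a}$ are derived equivalent. \qed

\begin{proof}[Proof of Corollary~\ref{C1}]
Here $V\cong\h\oplus\h$, so $\NN$ induces exactly those automorphisms of $W$ that preserve $\h$. Modulo inner automorphisms, these are the automorphisms of the Coxeter graph. On each orbit of hyperplanes, the shifts act by $c\mapsto\pm c$, the group $\Sg_0$ by $c\mapsto-1-c$, and the translation with $\rho(0)=0$, $\rho(1)=1+2j$ by $c\mapsto c+j$. Now apply Theorems~\ref{T1} and~\ref{T3}.

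Regularity is preserved by all these operations. If $c$ is regular, then $\OO_c$ is semisimple and $B_c$ is Morita equivalent to $H_c$ \cite{BEG1}. Any $\pi$ can be made admissible, without changing $\pi a$, by reordering its values on each level set of $a$. For regular $c$ it is then monotone. Theorem~\ref{T2} gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
$(a)$ Composing $\pi$ with a shift does not affect monotonicity, and changes at most the sign of the new parameter. So it suffices to consider the translations $c\mapsto c+j$. For these,
$$h_{a,\pi}(\tau)=\frac{2(c+j)}{\dim\tau}\sum_\alpha n_{\alpha,1}(\tau).$$
Since $c$ is not regular, some standard module is reducible. The inequalities in the definition of monotonicity therefore say that $c+j$ has the same sign as $c$. Admissibility is automatic unless $c\in\frac12+\Z$, and in that case it is the same sign condition. This proves $(a)$.

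$(b)$ We have $H_c\e H_c\ne H_c$ exactly for the non-regular $c\in(-1,0)$ \cite[Corollary 4.2]{BE}. These are also exactly the values for which $B_c$ has infinite global dimension \cite[Theorem 5.5]{E}. So a Morita equivalence between $B_c$ and $B_{c'}$ forces both parameters, or neither, to lie in this set. If both do, then $c'\in\pm c+\Z$ by Proposition~\ref{P1}. Hence $c'\in\{c,-1-c\}$, and the algebras are isomorphic. If neither does, we apply $(a)$.
\end{proof}

\section{Concluding Remarks}

At the end of \cite[\S6]{BEG2} it is asked whether the Morita classification is related to the monodromy of the Dunkl system. Our results give a precise answer. By Theorem~\ref{T3}, the derived class of $H_a$ carries exactly the information of the eigenvalues $\exp(2\pi i\,a_\alpha(m)/\ell_\alpha)$ of the local monodromies, up to rescaling, reordering and the action of $\NN$. By Theorem~\ref{T2} and Proposition~\ref{P2}, the Morita class remembers in addition the monodromy representations themselves, as families over the formal disc $a+\hbar\nu$.

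Two points are left open, both for spherical algebras with $H_a\e H_a\ne H_a$. We have not classified these up to derived equivalence. Also, beyond the symmetric groups, we have not reduced the criterion of Theorem~\ref{T2}$(b)$ for them to inequalities.

\section{Appendix: Two Lemmas on Reflexive Modules}

The first lemma is a variant of a classical argument of Grothendieck and Horrocks; compare \cite{Ho}.

\begin{lemma}\label{A1}
Let $P$ be a regular local ring, $Y=\Spec P/J$ a regular closed subscheme, and $Y^\circ\subset Y$ an open set whose complement has codimension at least $3$. Let $M$ be a reflexive $P$-module. If $M$ is locally free at the points of $Y^\circ$ and $M|_{Y^\circ}$ is a trivial bundle, then $M$ is free.
\end{lemma}

\begin{proof}
We may assume that $P$ is complete. We have $H^0(Y^\circ,\OO)=P/J$ and $H^1(Y^\circ,\OO)=0$. The sheaves $J^jM/J^{j+1}M$ are trivial bundles on $Y^\circ$. So a trivialization of $M/JM$ over $Y^\circ$ lifts to compatible trivializations of all the $M/J^jM$. This gives a map
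$$M\longrightarrow\varprojlim H^0(Y^\circ,M/J^jM)\cong P^r$$
which is bijective at the points of $Y^\circ$. Since $P$ is factorial, the determinant of this map is an element of $P$. Its image in $P/J$ is invertible on $Y^\circ$, so it is a unit. The map is therefore bijective in codimension one, and hence bijective by reflexivity.
\end{proof}

The second lemma uses the notation of Section 3. It is an instance of the principle that a rigid module is invariant under a connected group of automorphisms.

\begin{lemma}\label{A2}
Let $E$ be a reflexive $\Lambda$-module such that $\End_\Lambda(E)$ is a maximal Cohen--Macaulay $\hat Z$-module. Then $\phi^*E\cong E$ for every $W$-equivariant $k$-automorphism $\phi$ of $\hat S$.
\end{lemma}

\begin{proof}
The locally free locus $\Omega\subset\Spec\hat S$ of $E$ has complement of codimension at least $3$. By the Cohen--Macaulay hypothesis, $H^1(\Omega,\mathcal{E}nd\,E)^W=0$. So every self-extension of $E$ splits over $\Omega$, and then everywhere by reflexivity. Thus $\Ext^1_\Lambda(E,E)=0$.

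View $\phi$ as a formal map $V\to V$, and put $\phi_t=(1-t)\,\mathrm{id}+t\phi$. This is an equivariant automorphism for $t$ in an open set $\Theta\subset\mathbb A^1$ containing $0$ and $1$. The modules $E_t=\phi_t^*E$ form a flat family, and none of them has self-extensions. So for each closed point $t_0\in\Theta$, the family is trivial over $k[[t-t_0]]$.

Let $\mathfrak m\subset\hat S$ be the maximal ideal. For each $j$, the modules $E_t/\mathfrak m^jE_t$ form an algebraic family of finite-dimensional modules over $\Theta$. By the above, its generic member is isomorphic, after a field extension, to each of its closed members. By the Noether--Deuring theorem, $E_0/\mathfrak m^jE_0\cong E_1/\mathfrak m^jE_1$ for all $j$.

The finite-dimensional spaces $\Hom_\Lambda(E_0/\mathfrak m^jE_0,E_1/\mathfrak m^jE_1)$ satisfy the Mittag-Leffler condition. So some homomorphism $E_0\to E_1$ is bijective modulo $\mathfrak m$. It is surjective by Nakayama's lemma, and injective because the two modules are torsion-free of the same rank.
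\end{proof}

\begin{thebibliography}{GGOR}
\footnotesize
\bibitem[BJ]{BJ} V.~Bavula, D.~Jordan, \emph{Isomorphism problems and groups of automorphisms for generalized Weyl algebras}, Trans. Amer. Math. Soc. \textbf{353} (2001), 769--794.
\bibitem[BC]{BC} Yu.~Berest, O.~Chalykh, \emph{Quasi-invariants of complex reflection groups}, Compos. Math. \textbf{147} (2011), 965--1002.
\bibitem[BEG1]{BEG1} Yu.~Berest, P.~Etingof, V.~Ginzburg, \emph{Cherednik algebras and differential operators on quasi-invariants}, Duke Math. J. \textbf{118} (2003), 279--337.
\bibitem[BEG2]{BEG2} Yu.~Berest, P.~Etingof, V.~Ginzburg, \emph{Morita equivalence of Cherednik algebras}, J. Reine Angew. Math. \textbf{568} (2004), 81--98.
\bibitem[BE]{BE} R.~Bezrukavnikov, P.~Etingof, \emph{Parabolic induction and restriction functors for rational Cherednik algebras}, Selecta Math. \textbf{14} (2009), 397--425.
\bibitem[BFG]{BFG} R.~Bezrukavnikov, M.~Finkelberg, V.~Ginzburg, \emph{Cherednik algebras and Hilbert schemes in characteristic $p$}, Represent. Theory \textbf{10} (2006), 254--298.
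\bibitem[BK]{BK} R.~Bezrukavnikov, D.~Kaledin, \emph{McKay equivalence for symplectic resolutions of quotient singularities}, Proc. Steklov Inst. Math. \textbf{246} (2004), 13--33.
\bibitem[BG]{BG} K.~Brown, I.~Gordon, \emph{Poisson orders, symplectic reflection algebras and representation theory}, J. Reine Angew. Math. \textbf{559} (2003), 193--216.
\bibitem[CBH]{CBH} W.~Crawley-Boevey, M.~Holland, \emph{Noncommutative deformations of Kleinian singularities}, Duke Math. J. \textbf{92} (1998), 605--635.
\bibitem[DO]{DO} C.~Dunkl, E.~Opdam, \emph{Dunkl operators for complex reflection groups}, Proc. London Math. Soc. \textbf{86} (2003), 70--108.
\bibitem[E]{E} P.~Etingof, \emph{Symplectic reflection algebras and affine Lie algebras}, Mosc. Math. J. \textbf{12} (2012), 543--565.
\bibitem[EG]{EG} P.~Etingof, V.~Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. \textbf{147} (2002), 243--348.
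\bibitem[Gi]{Gi} V.~Ginzburg, \emph{On primitive ideals}, Selecta Math. \textbf{9} (2003), 379--407.
\bibitem[GGOR]{GGOR} V.~Ginzburg, N.~Guay, E.~Opdam, R.~Rouquier, \emph{On the category $\OO$ for rational Cherednik algebras}, Invent. Math. \textbf{154} (2003), 617--651.
\bibitem[GS]{GS} I.~Gordon, J.~T.~Stafford, \emph{Rational Cherednik algebras and Hilbert schemes}, Adv. Math. \textbf{198} (2005), 222--274.
\bibitem[Ho]{Ho} G.~Horrocks, \emph{Vector bundles on the punctured spectrum of a local ring}, Proc. London Math. Soc. \textbf{14} (1964), 689--713.
\bibitem[L1]{L1} I.~Losev, \emph{Derived equivalences for rational Cherednik algebras}, Duke Math. J. \textbf{166} (2017), 27--73.
\bibitem[L2]{L2} I.~Losev, \emph{Derived equivalences for symplectic reflection algebras}, Int. Math. Res. Not. (2021); arXiv:1704.05144.
\bibitem[Ri]{Ri} J.~Rickard, \emph{Derived equivalences as derived functors}, J. London Math. Soc. \textbf{43} (1991), 37--48.
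\bibitem[Ro]{Ro} R.~Rouquier, \emph{$q$-Schur algebras and complex reflection groups}, Mosc. Math. J. \textbf{8} (2008), 119--158.
\bibitem[T]{T} A.~Tikaradze, \emph{Morita equivalence problem for symplectic reflection algebras}, arXiv:2404.03811.
\end{thebibliography}
\end{document}
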